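\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,url}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem*{claim}{Claim}
\newtheorem*{problem}{Problem}
\newtheorem*{adef}{Definition}

\def\eps{\varepsilon}
\def\CC{\mathcal{C}}
\def\DD{\mathcal{D}}
\def\GG{\mathcal{G}}
\def\HH{\mathcal{H}}
\def\II{\mathcal{I}}

\title{On the number of maximal Sidon sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set of integers is a Sidon set if it contains no non-trivial solution to $x+y=z+w$. We prove that $\{1,\dots,n\}$ has $7^{(1+o(1))\sqrt{n/7}}$ maximal Sidon subsets, which determines the exponent in a problem of Cameron and Erd\H{o}s. For $n^{1/3+\eta}\le t=o(\sqrt n)$ we also determine, up to a factor $e^{o(t)}$, the number of Sidon subsets of size $t$ and the number of maximal Sidon subsets of size at most $t$. The proof gives an algorithm, with optimal exponent, for listing the maximal Sidon subsets of any subset of $\{1,\dots,n\}$.
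\end{abstract}

\maketitle

\section{Introduction}

Three questions are usually asked about the subsets of $[n]:=\{1,\dots,n\}$ that avoid the solutions to a linear equation: how large they can be, how many there are, and how many of them are maximal under inclusion. For $x+y=z$ all three have been answered. For $x+y=z+w$, whose solution-free sets are the \emph{Sidon sets}, the first was answered asymptotically in the 1940s, and the exponent in the second was found very recently. The third goes back to Cameron and Erd\H{o}s and is the subject of this paper.

Our main result is that $[n]$ has
$$7^{(1+o(1))\sqrt{n/7}}=2^{(1.061\ldots+o(1))\sqrt n}$$
maximal Sidon subsets, almost all of which have $(1+o(1))\sqrt{n/7}$ elements (see Theorem~\ref{thm:main} in Section~\ref{sec:maximal}). We also count by size. If $n^{1/3+\eta}\le t=o(\sqrt n)$, then $[n]$ has $((1.196\ldots+o(1))n/t^2)^t$ Sidon subsets of size $t$, and $((1+o(1))n/t^2)^t$ maximal Sidon subsets of size at most $t$ (see Section~\ref{sec:size}). Finally, the maximal Sidon subsets of any $A\subseteq[n]$ can be listed by a randomised algorithm in time $7^{(1+o(1))\sqrt{n/7}}$ (see Section~\ref{sec:listing}).

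The upper bounds have two ingredients. The first, proved in Section~\ref{sec:structure}, says that once a little information about a Sidon set has been revealed, most of the set is a partial transversal of known disjoint cells $C$ with $\sum\sqrt{|C|}\le(1+o(1))\sqrt n$. For small $t$ the cells have polynomial size, and to handle this we show that the popular differences and sums of a container have small doubling. The second ingredient is a bound on the number of maximal partial transversals. It needs no information about the solutions that remain among the cells, except that each involves at most four elements.

We describe earlier work in Section~\ref{sec:background} and state the results we quote in Section~\ref{sec:tools}.

\subsection{Background on counting solution-free sets}\label{sec:background}

\subsubsection{Sidon sets}
A set $S$ is a \emph{Sidon set} if $x+y=z+w$ with $x,y,z,w\in S$ implies $\{x,y\}=\{z,w\}$. By the upper bound of Erd\H{o}s and Tur\'an~\cite{ET} and the construction of Singer~\cite{singer}, the largest Sidon subset of $[n]$ has $(1+o(1))\sqrt n$ elements.

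Cameron and Erd\H{o}s~\cite{CE1} asked for the number of Sidon subsets of $[n]$. Kohayakawa, Lee, R\"odl and Samotij~\cite{KLRS} showed that it is $2^{O(\sqrt n)}$. They also showed that for $t\ge n^{1/3+\eta}$ at most $(Kn/t^2)^t$ of these sets have size $t$, where $K$ is an absolute constant. Saxton and Thomason~\cite{ST,ST2} constructed $5^{(1/2+o(1))\sqrt n}$ Sidon subsets by lifting a Sidon set from a cyclic group. Yang~\cite{yang2} recently proved the matching upper bound using containers, having earlier solved the corresponding problem for $C_4$-free graphs~\cite{yang1}. Yang's bound also follows from the case $t=\sqrt n$ of Theorem~\ref{thm:structure} below, and we claim no novelty for that consequence. Our proofs do not rely on~\cite{yang1,yang2}.

\subsubsection{Maximal solution-free sets}
A solution-free subset of $A$ is \emph{maximal} if no other solution-free subset of $A$ contains it. There are $\Theta(2^{n/2})$ sum-free subsets of $[n]$~\cite{green,sap}. Answering a question of Cameron and Erd\H{o}s~\cite{CE2}, Balogh, Liu, Sharifzadeh and Treglown~\cite{BLST,BLST2} proved that $\Theta(2^{n/4})$ of them are maximal. Like Wolfovitz~\cite{wolf}, they combined containers with bounds of Moon--Moser type~\cite{MM} on the number of maximal independent sets. We follow the same broad plan.

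For Sidon sets, Cameron and Erd\H{o}s asked whether the number of maximal sets is $2^{o(\sqrt n)}$, and whether it is at least $2^{n^c}$ for some $c>0$ (see~\cite{erdos,bloom}). As noted in~\cite{bloom}, the construction of Saxton and Thomason gives the lower bound $2^{(0.16+o(1))\sqrt n}$, which answers these two questions but leaves the exponent open. The best upper bound that we know of is the total number of Sidon sets, $2^{(1.160\ldots+o(1))\sqrt n}$.

Algorithmic questions about solution-free sets were introduced by Meeks and Treglown~\cite{MT}, whose closing problems mention both the Sidon equation and the counting of maximal sets. Edwards and Noble~\cite{EN} showed that finding a largest solution-free subset is NP-hard for every equation in at least three variables.

\subsection{Notation and tools}\label{sec:tools}
Logarithms are natural. A \emph{partial transversal} of a family $\CC$ of disjoint sets is a subset of $\bigcup\CC$ that meets each member of $\CC$ at most once. For a hypergraph $H$, we write $e(H)$ for its number of edges and $\Delta_j(H)$ for the largest number of edges containing a given $j$-set.

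We use the container method of Balogh, Morris and Samotij~\cite{BMS} and of Saxton and Thomason~\cite{ST}. The following is a special case of~\cite[Corollary 3.6]{ST}.

\begin{thm}\label{thm:ST}
For each $r\ge2$ there is a constant $c$ with the following property. Let $H$ be an $r$-uniform hypergraph with $N$ vertices and at least one edge, and let $0<\tau\le1/c$. Suppose that $e(H)\ge cN\Delta_j(H)\tau^{1-j}$ for $2\le j\le r$. Then there is a family of at most $\exp(c\tau N\log(1/\tau))$ vertex sets, each spanning at most $e(H)/2$ edges, such that every independent set lies in one of them.
\end{thm}

We may apply this again inside every container that still has too many edges. After at most $r\log_2N$ rounds we obtain the following.

\begin{cor}\label{cor:containers}
Let $r$ and $\tau$ be as above, and let $H$ be an $r$-uniform hypergraph with at most $N$ vertices, where $N\ge2$. There is a family of $\exp(O(\tau N\log N\log(1/\tau)))$ vertex sets, each spanning $O(N\max_{2\le j\le r}\Delta_j(H)\tau^{1-j})$ edges, such that every independent set lies in one of them.
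\end{cor}

We also need the Pl\"unnecke--Ruzsa inequality (see~\cite[Corollary 6.29]{TV}). Here $jB$ is the $j$-fold sumset of $B$.

\begin{thm}\label{thm:PR}
If $Z,B\subseteq\mathbb Z$ are finite and non-empty and $|Z+B|\le K|Z|$, then $|jB-jB|\le K^{2j}|Z|$ for all $j\in\mathbb N$.
\end{thm}

\section{The structure of Sidon sets}\label{sec:structure}

Throughout this section $\eta>0$ is fixed, $n$ is sufficiently large, and $t$ is a real number with $n^{1/3+\eta}\le t\le\sqrt n$. Set
$$L:=\log n,\qquad f:=n/t^2,\qquad N:=4tfL^2.$$
Then $1\le f\le tn^{-3\eta}$. In particular $fn^{o(1)}\le t/L^a$ for every fixed $a$, and we use this without comment.

\begin{adef}
A \emph{template} is a triple $(R,U,\CC)$ in which $R$, $U$ and the members of $\CC$ are pairwise disjoint subsets of $[n]$. The members of $\CC$ are its \emph{cells}. A set $S$ \emph{fits} the template if $R\subseteq S$ and $S\setminus(R\cup U)$ is a partial transversal of $\CC$.
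\end{adef}

\begin{thm}\label{thm:structure}
There is a family of $\exp(O(t/L))$ templates such that every Sidon subset of $[n]$ fits one of them, and each of them satisfies
\begin{equation}\label{eq:template}
|R|=O(t/L^2),\qquad |U|=O(tf/L^2),\qquad \sum_{C\in\CC}\sqrt{|C|}\le\big(1+O(L^{-1/2})\big)\sqrt n.
\end{equation}
\end{thm}

Call a family \emph{small} if it has $\exp(O(t/L))$ members. For example, the subsets of $[n]$ of size $O(t/L^2)$ form a small family.

In Section~\ref{sec:popular} we place each Sidon set in a container where most solutions to $x+y=z+w$ come from a few popular translations and reflections. In Section~\ref{sec:doubling} we show that these maps have few distinct compositions, and in Section~\ref{sec:cells} we use them to cut the container into cells.

\subsection{Popular symmetries}\label{sec:popular}
A \emph{symmetry} is a translation $x\mapsto x+h$ or a reflection $x\mapsto h-x$, where $h\in\mathbb Z$. The symmetries form a group under composition. For $T\subseteq[n]$ and $a>0$, set
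$$r_T(g):=|\{x\in T: g(x)\in T\}|\qquad\text{and}\qquad \GG_a(T):=\{g: r_T(g)\ge tfL^{-a}\}.$$
The set $\GG_a(T)$ is closed under inverses, contains the identity unless it is empty, and can only shrink when $T$ does.

A Sidon set $S$ has $r_S(g)\le1$ for each non-trivial translation $g$, and $r_S(g)\le2$ for each reflection $g$. This gives the following.

\begin{obs}\label{obs}
If $S$ is a Sidon set and $g,g'$ are distinct symmetries, then $|g(S)\cap g'(S)|\le2$.
\end{obs}

The first half of the next proof is the algorithm of Kleitman and Winston~\cite{KW}, applied as in~\cite{KLRS}.

\begin{lemma}\label{lem:first}
There is a small family of pairs $(R,T)$ of disjoint subsets of $[n]$ such that every Sidon set $S\subseteq[n]$ satisfies $R\subseteq S\subseteq R\cup T$ for one of them, and each pair has the following properties:
\begin{itemize}
\item[(i)] $|R|=O(t/L^2)$ and $|T|\le N$;
\item[(ii)] $|\GG_a(T)|\le fL^{a+6}$ for $a\in\{100,200\}$.
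\end{itemize}
\end{lemma}

\begin{proof}
Set $s:=\lceil t/L^2\rceil$. If $|S|\le s$, take the pair $(S,\emptyset)$. Otherwise choose $S_0\subseteq S$ of size $s$, and let $G$ be the graph on $[n]\setminus S_0$ in which distinct $x,y$ are adjacent when $x-y\in S_0-S_0$. Then $S\setminus S_0$ is independent in $G$.

Let $T\subseteq[n]\setminus S_0$ with $|T|>N$, and note that $N\ge4n/s$. Since $S_0$ is a Sidon set, the equation $x+b=y+b'$ has exactly $|T|s+2e(G[T])$ solutions with $x,y\in T$ and $b,b'\in S_0$. By the Cauchy--Schwarz inequality it has at least $|T|^2s^2/(2n)$. So $G[T]$ has a vertex of degree at least $|T|s^2/(4n)\ge|T|/(4fL^4)$.

Start with $T:=[n]\setminus S_0$ and $S_1:=\emptyset$. While $|T|>N$, let $v$ be the least vertex of maximum degree in $G[T]$. If $v\notin S$, delete $v$ from $T$. If $v\in S$, add it to $S_1$ and delete it and its neighbours from $T$. Each addition to $S_1$ multiplies $|T|$ by at most $1-1/(4fL^4)$, so at the end $|S_1|=O(fL^5)$. With $R:=S_0\cup S_1$ we now have (i) and $R\subseteq S\subseteq R\cup T$. Moreover, $T$ is determined by $S_0$ and $S_1$.

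Next we arrange (ii), for each of the two values of $a$ in turn. Suppose that it fails, and take $M:=\lceil fL^{a+6}\rceil$ members $g$ of $\GG_a(T)$. By Observation~\ref{obs}, the sizes of the $M$ sets $T\cap g(S)$ sum to at most $|T|+M^2$. So one of these maps $g$ satisfies
$$|T\cap g(S)|\le N/M+M=O(tL^{-a-4}).$$
Set $X:=\{x\in T:g(x)\in T\}$. Then $|X|\ge tfL^{-a}$ and $|S\cap X|=O(tL^{-a-4})$. Delete $X$ from $T$, add $S\cap X$ to $R$, and repeat until (ii) holds.

There are $O(L^{a+2})$ such rounds, so $R$ gains $O(t/L^2)$ elements. The final pair is determined by $S_0$, $S_1$, the final set $R$ and the sequence of chosen maps. Each map has at most $4n$ possibilities, so the pairs form a small family.
\end{proof}

A \emph{parallelogram} is a set $\{x,y,z,w\}$ of four distinct integers with $x+y=z+w$. Its partition into two pairs of equal sum is unique. We say that it is \emph{generated} by a set $\GG$ of symmetries if it can be written as $\{u,g(u),v,g(v)\}$ with $g\in\GG$. A Sidon set contains no parallelogram and no \emph{progression}, by which we mean a set $\{x-d,x,x+d\}$ with $d>0$.

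\begin{lemma}\label{lem:second}
Let $T\subseteq[n]$ with $|T|\le N$, and let $a\in\{20,100\}$. There is a small family of subsets of $T$ such that every Sidon subset of $T$ lies in one of them, and each of them contains
\begin{itemize}
\item[(i)] $O(nf^2L^{7-a})$ parallelograms that are not generated by $\GG_a(T)$, and
\item[(ii)] $O(tf^3L^{12})$ progressions.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H$ be the hypergraph on $T$ whose edges are the parallelograms not generated by $\GG_a(T)$. Any edge containing two given points $x$ and $y$ has the form $\{x,y,v,g(v)\}$, where $g$ is either the translation or the reflection taking $x$ to $y$. Here $g\notin\GG_a(T)$, so there are fewer than $tfL^{-a}$ choices for $v$. Thus $\Delta_2(H)\le2tfL^{-a}$. Also $\Delta_3(H)\le3$ and $\Delta_4(H)\le1$.

Apply Corollary~\ref{cor:containers} with $\tau:=1/(fL^5)$. Since $\tau N=4t/L^3$, the resulting family is small. The number of edges in each member is
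$$O\big(N\max\{tf^2L^{5-a},\,f^3L^{15}\}\big)=O(nf^2L^{7-a}).$$
Inside each member, apply the corollary with the same $\tau$ to the hypergraph of progressions, which has $\Delta_2\le3$. This leaves $O(N\tau^{-2})=O(tf^3L^{12})$ progressions.
\end{proof}

\subsection{Composing popular symmetries}\label{sec:doubling}
Write $\GG^j$ for the set of compositions of $j$ members of $\GG$. When $f$ is a power of $n$, the trivial bound $|\GG^j|\le|\GG|^j$ is too weak for us. The next lemma replaces it.

\begin{lemma}\label{lem:doubling}
Let $T_1$ be one of the sets $T$ from Lemma~\ref{lem:first}, and let $T_2$ be one of the sets obtained by applying Lemma~\ref{lem:second} to $T_1$ with $a=100$. Set $\GG:=\GG_{20}(T_2)$. If $|\GG|\ge f/L^4$, then $|\GG^j|\le fL^{O(j)}$ for all $j\in\mathbb N$.
\end{lemma}

\begin{proof}
Write $\GG':=\GG_{100}(T_1)$ and $\GG'':=\GG_{200}(T_1)$. Then $\GG\subseteq\GG'$, $|\GG'|\le fL^{106}$ and $|\GG''|\le fL^{206}$. If $f\le L^{100}$ the trivial bound suffices, so assume that $f>L^{100}$.

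\begin{claim}
For all $g_1,g_2\in\GG$, there are $\Omega(fL^{-84})$ pairs $(h_1,h_2)\in\GG''\times\GG''$ with $h_1^{-1}h_2=g_1g_2^{-1}$.
\end{claim}

\noindent For $i=1,2$ let $X_i:=\{x\in T_2:g_i(x)\in T_2\}$, so that $|X_i|\ge D:=tfL^{-20}$. Let $P$ be the set of pairs $(x,y)\in X_1\times X_2$ for which translation by $y-x$ is not in $\GG'$. These pairs have $x\ne y$, and $|P|\ge D(D-|\GG'|)\ge D^2/2$. By the Cauchy--Schwarz inequality, the number of choices of $(x,y),(x',y')\in P$ with $y-x=y'-x'$ is at least
$$\frac{|P|^2}{2n}\ge\frac{nf^2}{8L^{80}}.$$
In at most $3N^2=48nfL^4$ of these choices the four points are not distinct. In $O(nf^2L^{-93})$ of them they form a parallelogram not generated by $\GG'$. Both numbers are negligible.

In every other case the parallelogram is generated by some $g\in\GG'$. Up to inversion, $g$ is translation by $y-x$, translation by $x'-x$, or the reflection exchanging $x$ with $y'$ and $y$ with $x'$. The definition of $P$ excludes the first. So we may assume that $g$ maps $\{x,y\}$ onto $\{x',y'\}\subseteq T_2$, and then $(x',y')$ is determined by $g$, $x$ and $y$. Hence
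$$\sum_{g\in\GG'}|g(X_1)\cap T_2|\,|g(X_2)\cap T_2|\ge\frac{nf^2}{16L^{80}}.$$
The terms in which some factor is less than $tfL^{-200}$ contribute at most $|\GG'|NtfL^{-200}\le4nf^2L^{-92}$. Every term is at most $N^2=16nfL^4$. So there are $\Omega(fL^{-84})$ maps $g$ for which both factors are at least $tfL^{-200}$.

For such a $g$, set $h_i:=gg_i^{-1}$. This map takes $g_i(x)\in T_2$ to $g(x)$ for each $x\in X_i$, so $h_i\in\GG''$. Also $h_1^{-1}h_2=g_1g_2^{-1}$, which proves the claim.

\smallskip

Since $\GG$ is closed under inverses, the claim gives $|\GG^2|=O(|\GG''|^2L^{84}/f)\le fL^{O(1)}$. Let $B_+$ and $B_-$ be the sets of integers $h$ for which $x\mapsto x+h$ and $x\mapsto h-x$, respectively, belong to $\GG$. Then $0\in B_+=-B_+$, and each of $B_++B_+$, $B_++B_-$ and $B_--B_-$ has size at most $|\GG^2|$.

Put $B:=B_+\cup B_-$, and let $Z$ be the larger of $B_+$ and $-B_-$. Then $|Z|\ge f/(2L^4)$, so
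$$|Z+B|\le2|\GG^2|\le L^{O(1)}|Z|.$$
Every member of $\GG^j$ has the form $x\mapsto\pm x+h$ with $h\in jB-jB$. The lemma now follows from Theorem~\ref{thm:PR}.
\end{proof}

\subsection{Cutting a container into cells}\label{sec:cells}
We form the cells by the standard ball-growing procedure (see for example~\cite{awer}), and bound their sizes by a weighted form of the argument of Erd\H{o}s and Tur\'an~\cite{ET}. Set $\delta:=L^{-1/2}$, and let $J$ be the least integer with $(1+\delta)^{J-1}\ge L^8$. Then $J=O(L^{1/2}\log L)$, so $L^{O(J)}=n^{o(1)}$.

\begin{lemma}\label{lem:cells}
Let $\GG$ be a set of symmetries that contains the identity and is closed under inverses. Suppose that $T\subseteq[n]$ has at most $N$ elements, $O(nf^2L^{-13})$ parallelograms not generated by $\GG$, and $O(tf^3L^{12})$ progressions. Then $T$ can be partitioned into a set $U$ and the members of two families $\CC$ and $\DD$ so that:
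\begin{itemize}
\item[(i)] if $x,y$ lie in the same member of $\CC\cup\DD$, then $y=g(x)$ for some $g\in\GG^{2J}$;
\item[(ii)] $|\DD|=O(t/L^2)$, and $\CC\cup\DD$ is empty unless $|\GG|\ge f/L^4$;
\item[(iii)] $|U|=O(tf/L^2)$;
\item[(iv)] $\sum_{C\in\CC}\sqrt{|C|}\le(1+O(\delta))\sqrt n$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph on $T$ in which distinct $x,y$ are adjacent when $y=g(x)$ for some $g\in\GG$. Start with $U:=T$. For $v\in U$ write $B_j(v)$ for the ball of radius $j$ about $v$ in $\Gamma[U]$. While some $v\in U$ has $|B_1(v)|\ge f/L^4$, choose such a $v$ and proceed as follows.
\begin{itemize}
\item If $|B_{j+1}(v)|\le(1+\delta)|B_j(v)|$ for some $1\le j<J$, take the least such $j$. Add $B_{j+1}(v)$ to $\CC$, call $B_j(v)$ its \emph{core}, and delete $B_{j+1}(v)$ from $U$.
\item Otherwise $|B_J(v)|\ge fL^4$. Add $B_J(v)$ to $\DD$ and delete it from $U$.
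\end{itemize}
Property (i) is clear. Property (ii) holds because $|\DD|\le N/(fL^4)$ and $|B_1(v)|\le|\GG|$. Note also that every core has at least $f/L^4$ elements, and that no edge of $\Gamma$ joins two different cores.

For (iii), suppose that the final set $U$ is non-empty. Then $f>L^4$, and all degrees in $\Gamma[U]$ are less than $f/L^4$. The equation $x+y=z+w$ has at least $|U|^4/(2n)$ solutions in $U$, of which $O(|U|^2)$ have a repeated entry. A parallelogram generated by $\GG$ is determined, in at most three ways, by an edge of $\Gamma$ and one more point. Therefore
$$\frac{|U|^4}{2n}=O\big(|U|^2fL^{-4}+nf^2L^{-13}\big).$$
This gives $|U|=O(\sqrt{nf}/L^2)=O(tf/L^2)$.

For (iv), set $w(x):=|K|^{-1/2}$ if $x$ lies in a core $K$, and $w(x):=0$ for all other integers $x$. Give a pair $\{x,y\}$ the weight $w(x)w(y)$, which is at most $L^4/f$, and let $W(d):=\sum_xw(x)w(x+d)$. We will show that
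\begin{equation}\label{eq:excess}
\sum_{d\ge1}\max\{W(d)-1,0\}=O(n/L^2).
\end{equation}
Consider the pairs of positive weight. Discard those that lie inside a core, and discard $\{x,x+d\}$ whenever $\{x-d,x,x+d\}$ is a progression in $T$. The discarded pairs have total weight at most $N+O(tf^2L^{16})=O(n/L^2)$.

Fix $d\ge1$. The remaining pairs with difference $d$ are disjoint, and each meets two cores. Put two of these pairs in the same class if they meet the same two cores. The class belonging to cores $K$ and $K'$ has total weight at most
$$\frac{\min\{|K|,|K'|\}}{\sqrt{|K||K'|}}\le1.$$
Let $\omega_1,\omega_2,\dots$ be the weights of the classes, and let $\omega$ be their sum. Then
$$\omega-1\le\omega^2-\omega\le\sum_{i\ne j}\omega_i\omega_j\le2L^8f^{-2}\,b(d),$$
where $b(d)$ is the number of ways to choose two pairs from different classes.

Two such pairs form a parallelogram that meets at least three cores. This parallelogram is not generated by $\GG$, since otherwise it would split into two edges of $\Gamma$, each lying inside a core. Each parallelogram arises at most twice in this way, so $\sum_db(d)=O(nf^2L^{-13})$. This proves \eqref{eq:excess}.

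Finally, let $u:=\lfloor n/L\rfloor$. By the Cauchy--Schwarz inequality, \eqref{eq:excess} and the bound $W(0)\le N$,
$$\frac{u^2}{n+u}\Big(\sum_xw(x)\Big)^2\le\sum_{z\in\mathbb Z}\Big(\sum_{i=1}^uw(z-i)\Big)^2=uW(0)+2\sum_{d=1}^{u-1}(u-d)W(d)\le\big(1+O(1/L)\big)u^2.$$
So the sum of $\sqrt{|K|}$ over all cores $K$, which equals $\sum_xw(x)$, is at most $(1+O(1/L))\sqrt n$. Each member of $\CC$ is at most $1+\delta$ times as large as its core, and (iv) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $S\subseteq[n]$ be a Sidon set. Take a pair $(R_0,T_1)$ for $S$ from Lemma~\ref{lem:first}. Apply Lemma~\ref{lem:second} to $T_1$ with $a=100$ to obtain a set $T_2\supseteq S\setminus R_0$, and let $\GG:=\GG_{20}(T_2)$. If $\GG$ is empty then $|T_2|<tfL^{-20}$, and we use the template $(R_0,T_2,\emptyset)$.

Otherwise, apply Lemma~\ref{lem:second} to $T_2$ with $a=20$ to obtain a set $T_3\supseteq S\setminus R_0$. Take the partition $U,\CC,\DD$ of $T_3$ given by Lemma~\ref{lem:cells}, chosen to depend only on $T_3$ and $\GG$.

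If $x$ and $y$ are distinct elements of $S$ in the same member of $\CC\cup\DD$, then $y\in S\cap g(S)$ for some $g\in\GG^{2J}$ other than the identity. If this happens at all, then Lemma~\ref{lem:doubling} applies, by Lemma~\ref{lem:cells}(ii). So by Observation~\ref{obs} the number of such elements $y$ is at most $fn^{o(1)}=O(t/L^2)$.

Let $R_1$ consist of these elements together with $S\cap\bigcup\DD$. Since $|\DD|=O(t/L^2)$, we have $|R_1|=O(t/L^2)$. Then $S$ fits the template
$$\big(R_0\cup R_1,\ U,\ \{C\in\CC:C\cap R_1=\emptyset\}\big),$$
which satisfies \eqref{eq:template}. This template is determined by $(R_0,T_1)$, $T_2$, $T_3$ and $R_1$, each of which is chosen from a small family once its predecessors are known.
\end{proof}

\section{Counting maximal Sidon sets}\label{sec:maximal}

A cell of size $m$ offers a Sidon set $m+1$ options. One might expect a maximal Sidon set to have only $m$, but it can miss the cell, because solutions involving other cells may block all $m$ elements. In Section~\ref{sec:transversals} we show that such blocking gains nothing when $m\ge4$. We give the matching construction in Section~\ref{sec:lifts} and prove the main result in Section~\ref{sec:main}.

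\subsection{Maximal partial transversals}\label{sec:transversals}
For $x>0$ define
$$\phi(x):=\max\{x,\,1+3x/4\},\qquad \psi(x):=\frac{\log\phi(x)}{\sqrt x},\qquad \beta:=\max_{y>0}\frac{\log(1+y)}{\sqrt y}=0.8047\ldots.$$
For $x\le4$ we have $\phi(x)=1+3x/4$, and so $\psi(x)\le\beta\sqrt{3/4}<0.7$. For $x\ge4$ we have $\psi(x)=(\log x)/\sqrt x$, which increases to the value $2/e$ at $x=e^2$ and then decreases. Moreover,
\begin{equation}\label{eq:seven}
\psi(7)=0.7354\ldots>0.7351\ldots=\psi(8).
\end{equation}

The proof of the next lemma adapts the random sampling and branching of Fomin, Gaspers, Lokshtanov and Saurabh~\cite{FGLS}, whose setting corresponds to cells of size one.

\begin{lemma}\label{lem:transversal}
Let $\CC$ be a finite family of disjoint non-empty finite sets, and let $\HH$ be a family of non-empty subsets of $\bigcup\CC$, each of size at most $4$. Among the partial transversals of $\CC$ that contain no member of $\HH$, let $\II$ be the family of maximal ones. Then for every $\lambda>0$,
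$$\sum_{I\in\II}\lambda^{|I|}\le\prod_{C\in\CC}\phi(\lambda|C|).$$
\end{lemma}

\begin{proof}
Set $p_C:=\lambda/\phi(\lambda|C|)$. The definition of $\phi$ gives
$$p_C|C|\le1\qquad\text{and}\qquad 1-\tfrac34p_C|C|\ge1/\phi(\lambda|C|).$$
Choose a random partial transversal $X$ as follows. Independently for each $C\in\CC$, with probability $p_C|C|$ take a uniformly random element of $C$, and otherwise take none. Then, as long as the current set contains a member of $\HH$, take the first such member in some fixed order and delete one of its elements, chosen uniformly at random.

Fix $I\in\II$. If the current set is $I$, the process stops. If it properly contains $I$, then by the maximality of $I$ it contains a member of $\HH$. The chosen member is not a subset of $I$, so with probability at least $1/4$ the deleted element lies outside $I$. Thus, given a starting set $X\supseteq I$, the process ends at $I$ with probability at least $4^{-|X\setminus I|}$. Averaging over $X$, it ends at $I$ with probability at least
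\begin{equation}\label{eq:prob}
\prod_{C:\,C\cap I\ne\emptyset}p_C\prod_{C:\,C\cap I=\emptyset}\Big(1-\tfrac34p_C|C|\Big)\ge\frac{\lambda^{|I|}}{\prod_{C\in\CC}\phi(\lambda|C|)}.
\end{equation}
These probabilities sum to at most $1$.
\end{proof}

\begin{prop}\label{prop:generating}
Fix $\eta>0$. Let $n^{1/3+\eta}\le t\le\sqrt n$ and $0<\lambda\le10t^2/n$.
\begin{itemize}
\item[(i)] Summing over all Sidon subsets $S$ of $[n]$, we have $\sum_S\lambda^{|S|}\le\exp\big(\beta\sqrt{\lambda n}+o(t)\big)$.
\item[(ii)] Summing over the maximal Sidon subsets $S$ of any set $A\subseteq[n]$, we have
$$\sum_S\lambda^{|S|}\le\exp\Big(\sqrt{\lambda n}\,\max_{m\in\mathbb N}\psi(\lambda m)+o(t)\Big).$$
\end{itemize}
\end{prop}

\begin{proof}
Fix a template $(R,U,\CC)$ from Theorem~\ref{thm:structure}. The sets that fit it contribute at most
$$\lambda^{|R|}(1+\lambda)^{|U|}\prod_{C\in\CC}(1+\lambda|C|)\le e^{o(t)}\exp\Big(\beta\sqrt\lambda\sum_{C\in\CC}\sqrt{|C|}\Big)$$
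to the sum in (i). There are $e^{o(t)}$ templates and $\sqrt{\lambda n}=O(t)$, so (i) follows from \eqref{eq:template}.

For (ii), fix in addition the set $R':=S\cap(R\cup U)$, which is a Sidon subset of $A$. Let $\CC'$ be the family of non-empty sets $C\cap A$ with $C\in\CC$. Let $\HH$ consist of the minimal sets $E\subseteq\bigcup\CC'$ for which $R'\cup E$ is not a Sidon set. These sets are non-empty and have size at most $4$. If $S$ is maximal in $A$, then $S\setminus R'$ belongs to the family $\II$ defined by $\CC'$ and $\HH$. By Lemma~\ref{lem:transversal}, we may therefore replace $1+\lambda|C|$ by $\phi(\lambda|C|)$ in the calculation above.
\end{proof}

\subsection{Lifting a difference set}\label{sec:lifts}
Let $q$ be a prime with $m:=q^2+q+1\le n$, and set $k:=\lfloor n/m\rfloor$. By Singer's theorem~\cite{singer} there is a set $B\subseteq[m]$ of size $q+1$ such that each non-zero residue modulo $m$ is a difference of two elements of $B$ in exactly one way. A \emph{lift} of $B$ is a set
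$$\{b+i_bm:b\in B\},\qquad\text{where } 0\le i_b<k \text{ for all } b\in B.$$
Reducing modulo $m$ shows that every lift is a Sidon subset of $[n]$. This is the lifting used by Saxton and Thomason~\cite{ST2}, who took $k=4$ and counted subsets of lifts.

\begin{lemma}\label{lem:lifts}
The set $[n]$ has at least $2^{-k}k^{q+1}$ maximal Sidon subsets. If $k\ge10$ and $q\ge100k\log n$, then it has at least $2^{-k-1}k^{q+1}$ maximal Sidon subsets of size at most $q+1+k$.
\end{lemma}

\begin{proof}
Let $S\subseteq[n]$ be a Sidon set that contains a lift, and let $s_b\ge1$ be the number of its elements congruent to $b$ modulo $m$. Each of the differences $m,2m,\dots,km$ occurs at most once in $S$, so
\begin{equation}\label{eq:classes}
\sum_{b\in B}(s_b-1)\le k.
\end{equation}
Hence $S$ contains at most $\prod_bs_b\le2^k$ lifts. Each of the $k^{q+1}$ lifts lies in a maximal Sidon set, and the first statement follows.

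For the second statement, choose a lift $S_0$ uniformly at random. Fix $x\in[n]$ that is not congruent to an element of $B$. For each $a\in B$ there is a unique pair $(b,c)\in B^2$ with $x\equiv a+b-c\pmod m$, and necessarily $c\notin\{a,b\}$. Each element of $B$ occurs in at most four of these $q+1$ triples $(a,b,c)$. So we can select at least $q/12$ triples, no two of which share an element.

For each selected triple we have $x=a+b-c+hm$ with $-1\le h\le k+1$. If $i_a+i_b-i_c=h$, then $S_0\cup\{x\}$ is not a Sidon set. This equation has at least $k^2/4$ solutions among the $k^3$ choices of indices when $a\ne b$, and at least $k/4$ among the $k^2$ choices when $a=b$. So $S_0\cup\{x\}$ is a Sidon set with probability at most $\exp(-q/(48k))\le n^{-2}$.

It follows that at least half of the lifts cannot be extended by any such $x$. By \eqref{eq:classes}, a Sidon set containing one of these lifts has at most $q+1+k$ elements. We conclude as before.
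\end{proof}

\subsection{The main result}\label{sec:main}

\begin{thm}\label{thm:main}
The number of maximal Sidon subsets of $[n]$ is
$$7^{(1+o(1))\sqrt{n/7}},$$
and the upper bound holds for the maximal Sidon subsets of any set $A\subseteq[n]$. Moreover, for each fixed $\eps>0$, the proportion of maximal Sidon subsets of $[n]$ whose size differs from $\sqrt{n/7}$ by more than $\eps\sqrt n$ is $e^{-\Omega(\sqrt n)}$.
\end{thm}

\begin{proof}
Let $q$ be the largest prime with $7(q^2+q+1)\le n$. By the prime number theorem, $q=(1-o(1))\sqrt{n/7}$ and $k=7$ for large $n$. Lemma~\ref{lem:lifts} gives the lower bound.

By \eqref{eq:seven} and the description of $\psi$ preceding it, $\max_{m\in\mathbb N}\psi(\lambda m)=\psi(7\lambda)$ for all $\lambda$ in some neighbourhood of $1$. For such $\lambda$, Proposition~\ref{prop:generating}(ii) with $t=\sqrt n$ gives
$$\sum_S\lambda^{|S|}\le(7\lambda)^{\sqrt{n/7}}e^{o(\sqrt n)},$$
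where $S$ runs over the maximal Sidon subsets of $A$. Taking $\lambda=1$ gives the upper bound.

Taking a fixed $\lambda>1$ in this neighbourhood, we see that at most $\lambda^{-\eps\sqrt n}\,7^{\sqrt{n/7}}e^{o(\sqrt n)}$ of these sets have size greater than $\sqrt{n/7}+\eps\sqrt n$. A fixed $\lambda<1$ deals with the smaller sets in the same way.
\end{proof}

\section{Counting Sidon sets of a given size}\label{sec:size}

We now use the full range of $t$ in Theorem~\ref{thm:structure}. Part (i) of the next theorem gives the optimal constant in the bound of~\cite{KLRS}.

\begin{thm}\label{thm:size}
Fix $\eta>0$, and let $t=t(n)$ be an integer with $n^{1/3+\eta}\le t=o(\sqrt n)$.
\begin{itemize}
\item[(i)] The number of Sidon subsets of $[n]$ of size $t$ is $\big((\gamma+o(1))n/t^2\big)^t$, where $\gamma:=(e\beta/2)^2=1.196\ldots$.
\item[(ii)] The number of maximal Sidon subsets of $[n]$ of size at most $t$ is $\big((1+o(1))n/t^2\big)^t$.
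\end{itemize}
\end{thm}

\begin{proof}
Write $f=n/t^2$ as before, and note that $f\to\infty$.

For (i), apply Proposition~\ref{prop:generating}(i) with $\lambda:=4/(\beta^2f)$. It shows that the number of Sidon sets of size $t$ is at most $\lambda^{-t}e^{2t+o(t)}=(\gamma f)^te^{o(t)}$.

For the lower bound, let $y$ attain the maximum that defines $\beta$, and put $\theta:=y/(1+y)$. Differentiating gives $\log(1+y)=2\theta$. So $\beta=2\sqrt y/(1+y)$ and $e^2=(1+y)^{1+1/y}$, whence
$$\gamma=\theta(1-\theta)^{-(1-\theta)/\theta}.$$
In Section~\ref{sec:lifts}, take a prime $q=(1+o(1))t/\theta$, so that $k=(1+o(1))\theta^2f$. By Stirling's formula, the number of $t$-sets that lie in some lift is
$$\binom{q+1}{t}k^t=\Big(\theta^{-1}(1-\theta)^{-(1-\theta)/\theta}\cdot\theta^2f\Big)^te^{o(t)}=(\gamma f)^te^{o(t)}.$$

For (ii), apply Proposition~\ref{prop:generating}(ii) with $\lambda:=e^2/f<1$, and recall that $\psi\le2/e$. This gives the upper bound $\lambda^{-t}e^{2t+o(t)}=f^te^{o(t)}$.

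For the lower bound, the prime number theorem with its classical error term provides a prime $q$ with $t/\log^2n\le t-q\le2t/\log^2n$. Then $k=(1+o(1))f\le2tn^{-3\eta}$. So for large $n$ the conditions in the second part of Lemma~\ref{lem:lifts} hold, and $q+1+k\le t$. That lemma gives $2^{-k-1}k^{q+1}=f^te^{o(t)}$ maximal Sidon sets of size at most $t$.
\end{proof}

The exponent $1/3$ in (ii) cannot be lowered. Indeed, if $S$ is a maximal Sidon subset of $[n]$, then each element of $[n]$ equals $a+b-c$ or $(a+b)/2$ for some $a,b,c\in S$, and so $|S|=\Omega(n^{1/3})$.

\section{Listing maximal Sidon subsets}\label{sec:listing}

The proof of Theorem~\ref{thm:main} is constructive, and yields the following algorithm. The case $A=[n]$ shows that the exponent in its running time is best possible.

\begin{thm}\label{thm:listing}
There is a randomised algorithm that, given $A\subseteq[n]$, runs in time $7^{(1+o(1))\sqrt{n/7}}$ and lists all maximal Sidon subsets of $A$ with probability $1-o(1)$.
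\end{thm}

\begin{proof}
In~\cite{ST}, each container in Theorem~\ref{thm:ST} is produced from $O(\tau N)$ vertices by an algorithm that runs in polynomial time for fixed $r$. So, taking $t=\sqrt n$, each template in Theorem~\ref{thm:structure} can be computed in time polynomial in $n$ from a record of $O(\sqrt n/\log n)$ bits. Run through all such records, and keep those that yield a template satisfying \eqref{eq:template}.

For each of these templates, and each Sidon set $R'\subseteq A$ with $R\subseteq R'\subseteq R\cup U$, define $\CC'$ and $\HH$ as in the proof of Proposition~\ref{prop:generating}. There are $e^{o(\sqrt n)}$ cases. In each case we have
$$Q:=\prod_{C\in\CC'}\phi(|C|)\le7^{(1+o(1))\sqrt{n/7}}.$$
Run the process of Lemma~\ref{lem:transversal} $\lceil nQ\rceil$ times with $\lambda=1$. For each outcome $I$, record $R'\cup I$ if it is a maximal Sidon subset of $A$. At the end, remove duplicates.

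By \eqref{eq:prob}, a given maximal Sidon subset is missed with probability at most $e^{-n}$. There are at most $2^n$ such subsets, so the result follows.
\end{proof}

\section{Conclusions and open problems}

We have found the exponent in the number of maximal Sidon subsets of $[n]$. It is attained by lifting a difference set modulo some $m\sim n/7$, and almost all maximal Sidon sets have about the same size as these lifts. Our proof does not show that they have the same structure, since it does not identify the cells with residue classes.

\begin{problem}
Is it true that almost every maximal Sidon subset of $[n]$ becomes a Sidon set modulo some $m=(1+o(1))n/7$ after $o(\sqrt n)$ elements are deleted?
\end{problem}

Theorem~\ref{thm:size} does not cover $t=c\sqrt n$ with $0<c<1$ fixed. Proposition~\ref{prop:generating} still gives upper bounds there. However, for some values of $c$ these correspond to mixing cells of two different sizes, and we do not know whether they are attained.

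Finally, Lemma~\ref{lem:transversal} holds for forbidden sets of size at most $r$, with the same proof and with $1-1/r$ in place of $3/4$. It would therefore be interesting to find analogues of Theorem~\ref{thm:structure} for other equations, beginning with $x_1+x_2+x_3=y_1+y_2+y_3$.

\begin{thebibliography}{99}

\bibitem{awer} B. Awerbuch, Complexity of network synchronization, \emph{J. ACM} 32 (1985), 804--823.

\bibitem{BLST} J. Balogh, H. Liu, M. Sharifzadeh and A. Treglown, The number of maximal sum-free subsets of integers, \emph{Proc. Amer. Math. Soc.} 143 (2015), 4713--4721.

\bibitem{BLST2} J. Balogh, H. Liu, M. Sharifzadeh and A. Treglown, Sharp bound on the number of maximal sum-free subsets of integers, \emph{J. Eur. Math. Soc.} 20 (2018), 1885--1911.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in hypergraphs, \emph{J. Amer. Math. Soc.} 28 (2015), 669--709.

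\bibitem{bloom} T.F. Bloom, Erd\H{o}s Problem \#862, \url{https://www.erdosproblems.com/862}.

\bibitem{CE1} P. Cameron and P. Erd\H{o}s, On the number of sets of integers with various properties, in \emph{Number Theory} (R.A. Mollin, ed.), de Gruyter, Berlin, 1990, 61--79.

\bibitem{CE2} P. Cameron and P. Erd\H{o}s, Notes on sum-free and related sets, \emph{Combin. Probab. Comput.} 8 (1999), 95--107.

\bibitem{EN} K.J. Edwards and S.D. Noble, The complexity of solution-free sets of integers, arXiv:1812.09259.

\bibitem{erdos} P. Erd\H{o}s, Some of my forgotten problems in number theory, \emph{Hardy--Ramanujan J.} 15 (1992), 34--50.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, On a problem of Sidon in additive number theory, and on some related problems, \emph{J. London Math. Soc.} 16 (1941), 212--215.

\bibitem{FGLS} F.V. Fomin, S. Gaspers, D. Lokshtanov and S. Saurabh, Exact algorithms via monotone local search, \emph{J. ACM} 66 (2019), Article 8.

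\bibitem{green} B. Green, The Cameron--Erd\H{o}s conjecture, \emph{Bull. London Math. Soc.} 36 (2004), 769--778.

\bibitem{KW} D.J. Kleitman and K.J. Winston, On the number of graphs without 4-cycles, \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{KLRS} Y. Kohayakawa, S.J. Lee, V. R\"odl and W. Samotij, The number of Sidon sets and the maximum size of Sidon sets contained in a sparse random set of integers, \emph{Random Structures Algorithms} 46 (2015), 1--25.

\bibitem{MT} K. Meeks and A. Treglown, On the complexity of finding and counting solution-free sets of integers, arXiv:1704.03758.

\bibitem{MM} J.W. Moon and L. Moser, On cliques in graphs, \emph{Israel J. Math.} 3 (1965), 23--28.

\bibitem{sap} A.A. Sapozhenko, The Cameron--Erd\H{o}s conjecture, \emph{Dokl. Akad. Nauk} 393 (2003), 749--752.

\bibitem{ST} D. Saxton and A. Thomason, Hypergraph containers, \emph{Invent. Math.} 201 (2015), 925--992.

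\bibitem{ST2} D. Saxton and A. Thomason, Online containers for hypergraphs, with applications to linear equations, \emph{J. Combin. Theory Ser. B} 121 (2016), 248--283.

\bibitem{singer} J. Singer, A theorem in finite projective geometry and some applications to number theory, \emph{Trans. Amer. Math. Soc.} 43 (1938), 377--385.

\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.

\bibitem{wolf} G. Wolfovitz, Bounds on the number of maximal sum-free sets, \emph{European J. Combin.} 30 (2009), 1718--1723.

\bibitem{yang1} T. Yang, The number of $C_4$-free graphs, arXiv:2610.39595.

\bibitem{yang2} T. Yang, Hypergraph containers with deferred constraints, arXiv:2611.39808.

\end{thebibliography}

\end{document}
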